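\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[authoryear]{natbib}
\usepackage[title]{appendix}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{definition}{Definition}

\let\Pr\relax
\DeclareMathOperator\Pr{\mathbb{P}}
\DeclareMathOperator\E{\mathbb{E}}
\DeclareMathOperator\Res{Res}
\DeclareMathOperator\Lg{Lg}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1, #2\rangle}
\newcommand{\calB}{\mathcal B}
\newcommand{\calC}{\mathcal C}
\newcommand{\calT}{\mathcal T}
\newcommand{\calY}{\mathcal Y}

\title{\textbf{Computing the Entropy Rate of a Hidden Markov Chain in Polynomial Time}}
\author{Claude}
\date{Autonomous unpublished manuscript}

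\begin{document}

\maketitle

\begin{abstract}
We determine the complexity of computing the entropy rate of a hidden Markov chain, a problem that goes back to Blackwell. For a chain with $k$ hidden states described by $L$ bits, we give a deterministic algorithm which attains error $2^{-N}$ in time $L^{O(1)}(k+N)^{O(k)}$. It needs no positivity, irreducibility or mixing assumption. We prove that the problem is \#P-hard when $k$ is unbounded, and that under the Exponential Time Hypothesis the exponent has to grow linearly in $k$. The algorithm rests on a uniform bound for the Perron-Frobenius vectors of tilted stochastic matrices, which takes the place of the contraction estimates used so far. For fixed sizes, the same method computes in polynomial time the Markov capacity of any finite-state channel. It also shows that the Lyapunov exponent of any finite family of nonnegative rational matrices is a polynomial-time computable number whenever it is finite.
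\end{abstract}

\section{Introduction}

The subject of this paper is the computation of the entropy rate of a hidden Markov chain. A Markov chain moves among $k$ states which we cannot see, and at each step it emits a symbol from a finite alphabet. The entropy rate $h$ of the emitted sequence is the limit of its entropy per symbol. We are given the parameters of the chain, as rational numbers of total length $L$, and a precision $N$. Our task is to find $h$ within $2^{-N}$, using as little time as possible.

\subsection{Contributions}

When the states are visible, $h$ is given by Shannon's formula. When they are hidden, \citet{Bla57} expressed $h$ as an integral against the stationary law of the filter, which is typically not explicit. How to evaluate it efficiently has remained a central question about these processes, see the volume of~\citet{MPW11}. We know of no earlier algorithm with running time polynomial in $L$ and $N$, even for $k=2$.

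We settle the complexity of this problem. Our upper bound (Theorem~\ref{thm:upper}) is a deterministic algorithm with running time $L^{O(1)}(k+N)^{O(k)}$ on every input. Its output is a single rational function of the parameters, which approximates $h$ uniformly over all stationary chains of the given size. Our lower bound (Theorem~\ref{thm:lower}) shows that, under the Exponential Time Hypothesis, the exponent $O(k)$ is optimal up to a constant factor.

Two further results follow. The largest information rate of a finite-state channel over Markov inputs of a fixed order can be computed in polynomial time, although the objective need not be concave (Theorem~\ref{thm:capacity}). The Lyapunov exponent of any fixed system of nonnegative matrices, with an arbitrary pattern of zeros, can be computed in time polynomial in $N$ (Theorem~\ref{thm:nonneg}).

The idea comes from the analysis of Markovian bandits by~\citet{Mou19}, see also~\citet{MA19}. There a positive stochastic matrix is tilted to $P(i,j)e^{\theta f(j)}$. Whatever the tilt, the entries of the right Perron-Frobenius eigenvector have ratios at most $C=\max_{i,i',j}P(i,j)/P(i',j)$. Hence the log-moment-generating function of $n$ steps is within $\log C$ of $n$ times the log-eigenvalue, and no spectral gap enters. The likelihood of a hidden Markov chain is a product of such matrices, with the tilt chosen afresh by each observation. The eigenvector becomes random, but it obeys the same ratio bound. We show that this bound alone reduces the eigenvalue equation to a linear system of size polynomial in $\log C$ and $N$. Since only $\log C$ matters, we can afford to replace the zeros of an arbitrary chain by exponentially small numbers.

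Our results have the following limits. They concern approximation, so they give neither a closed form for $h$ nor a way to decide whether $h$ equals a given number. The lower bound on the exponent uses alphabets that grow with the input. We have not tried to make the constants practical.

\subsection{Related Work}

The first convergent bounds on $h$ are due to~\citet{Bir62}. They sum over all words of length $n$, and have error $O(1/n)$ in general and exponentially small error under positivity. The resulting running time is doubly exponential in $N$ in general, and exponential under positivity. Simulation, as in~\citet{ALVKZ06}, also takes time exponential in $N$. \citet{HM06} proved that $h$ is analytic in the parameters under positivity conditions.

The entropy rate is a Lyapunov exponent of a random matrix product, see~\citet{HGG06} and~\citet{JSS08}. The calculation of such exponents was raised as an open problem by~\citet{Kin73}. For a fixed family of positive matrices, the determinant method of~\citet{Pol10}, made effective by~\citet{JM19}, takes time subexponential in $N$. Polynomial collocation for holomorphic contractions, analyzed by~\citet{BS20}, converges fast enough to give time polynomial in $N$ for such a family, and~\citet{Ali26} obtains polynomial time for nonnegative $2\times2$ matrices under a hyperbolicity condition. These are the closest results to ours. They require uniform contraction, and their guarantees deteriorate as the contraction weakens. A chain described by $L$ bits may contract only by a factor $1-2^{-\Omega(L)}$ per step, or not at all. For more general nonnegative matrices, \citet{PJ13} give bounds that sum over all words of a given length.

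Some of our ingredients are known. The solution of the Poisson equation in Lemma~\ref{lem:basic}(c) is the formula of~\citet{BQ16}, adapted to our setting. Fitting a Poisson equation by least squares goes back at least to~\citet{SS85}, and rational approximation with geometrically spaced poles to~\citet{New64}. Our treatment of zero patterns is related to the structure theory of~\citet{PV12}. What we add is that the solution and the residual of the equation can both be interpolated on one small grid, which does not depend on the dynamics.

For the Markov capacity, \citet{VKAL08} generalized the Blahut-Arimoto algorithm, and~\citet{Han15} and~\citet{WHAM22} developed gradient methods. Their guarantees of global optimality rely on concavity, which can fail, as shown by~\citet{LH13}.

On the side of hardness, \citet{TB97} showed that Lyapunov exponents of signed matrices cannot be approximated algorithmically. \citet{Kie18} showed that approximating the total variation distance between hidden Markov models is \#P-hard. The way we split a formula into groups follows the reductions to $k$-SUM of~\citet{PW10}.

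\section{Problem Formulation}

\subsection{Hidden Markov Chains}

A hidden Markov chain has states $[k]=\{1,\ldots,k\}$ and an alphabet $\calY$ of size $r$. It is specified by a probability row vector $q$ and by nonnegative $k\times k$ matrices $M_y$, $y\in\calY$, whose sum $P$ is stochastic. The initial state $X_0$ has law $q$. From state $i$ the chain emits $y$ and moves to $j$ with probability $M_y(i,j)$. Writing $\one$ for the all-ones column vector,
\[
\Pr(Y_1=y_1,\ldots,Y_n=y_n)=qM_{y_1}\cdots M_{y_n}\one .
\]
This includes the \emph{state-emitting} chains, in which $M_y(i,j)=P(i,j)B(j,y)$ for a stochastic matrix $B$. There $M_y$ is the tilt of $P$ by the function $\log B(\cdot,y)$.

Let $\pi$ be the Ces\`aro limit of $qP^t$. It is the unique row vector such that
\begin{equation}\label{eqn:pi}
\pi P=\pi,\quad\text{and}\quad q-\pi=a(I-P)~\text{for some row vector}~a.
\end{equation}
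Let $H_n(x)$ be the entropy of $(Y_1,\ldots,Y_n)$ when $X_0$ has law $x$. Logarithms are natural unless a base is shown. The following fact is classical, and we include its proof in Appendix~\ref{app:upper}.

\begin{lemma}\label{lem:blocks}
The entropy rate $h=\lim_n H_n(q)/n$ exists, and
\[
\left|h-\frac{H_n(\pi)}{n}\right|\le\frac{\log k}{n},\quad\text{for all}~n\ge1.
\]
In particular $h$ depends on $q$ only through $\pi$.
\end{lemma}

\subsection{Entropy Computation with Prescribed Precision}

The entries of $q$ and of the matrices $M_y$ are given as fractions written in binary, with total length $L$. Time is measured in bit operations.

\begin{definition}
An algorithm \emph{computes the entropy rate} if, given a chain and an integer $N\ge1$ in unary, it returns a rational number $\hat h$ with $|\hat h-h|\le2^{-N}$.
\end{definition}

Let $d(k)$ be the infimum of the numbers $d$ for which some deterministic algorithm computes the entropy rate of all chains with at most $k$ states in time $O((L+N)^d)$. The implied constant may depend on $k$, and $d(k)=\infty$ if no such algorithm exists. We will bound $d(k)$ from both sides. The constants hidden in exponents such as $O(1)$ and $O(k)$ in our running times are absolute.

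\section{Lower Bound on the Running Time}

We use the Exponential Time Hypothesis (ETH) in the following form, which is equivalent to the usual one by~\citet{IPZ01}. There is a $\gamma_0>0$ such that no algorithm decides the satisfiability of 3-CNF formulas with $n$ clauses in time $O(2^{\gamma_0n})$.

Our hard chains emit a sequence of independent words, each drawn from a mixture. We vary the weight of one component. The curvature of the entropy in this weight comes from the words to which the other components give little mass. We arrange that these words encode the satisfying assignments of a formula. The details are in Appendix~\ref{app:lower}.

\begin{theorem}\label{thm:lower}\hfill
\begin{enumerate}[label=(\alph*)]
\item When $k$ is part of the input, computing the entropy rate is \#P-hard under polynomial-time Turing reductions, even for a binary alphabet.
\item Under ETH there is a $c>0$ such that $d(k)\ge ck$ for all large $k$. This holds even for irreducible state-emitting chains.
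\end{enumerate}
\end{theorem}

\section{Random Products of Tilted Matrices}

\subsection{Definition and Basic Properties}

A \emph{matrix system} is a finite strongly connected directed multigraph with vertex set $\Sigma$, in which each edge $e$ carries a probability $p_e>0$ and a nonnegative $k\times k$ matrix $M_e$. The probabilities of the edges leaving each vertex sum to one. We write $e^-$ and $e^+$ for the tail and the head of $e$, and $\Pi$ for the resulting transition matrix on $\Sigma$. For a nonnegative vector or matrix, $\|\cdot\|$ is the sum of the entries.

Let $e_1,e_2,\ldots$ be the edges traversed by the random walk. By the theorem of~\citet{FK60} there is a constant $\lambda\in[-\infty,\infty)$, the \emph{Lyapunov exponent}, such that from any starting vertex
\[
\frac1n\log\|M_{e_1}\cdots M_{e_n}\|\to\lambda\quad\text{almost surely}.
\]
For an integer $R\ge1$, we call the system \emph{$R$-bounded} if $k\le2^R$ and all the matrix entries lie in $[2^{-R},2^R]$. The convergence then also holds in mean. We write $\calB=[2^{-3R},1]^k$.

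Consider functions $V(\sigma,x)$ of a vertex $\sigma$ and a positive row vector $x$. We call $V$ \emph{admissible} if $V(\sigma,x)-\log\|x\|$ is bounded and does not change when $x$ is rescaled. Define
\[
(\calT V)(\sigma,x)=\sum_{e:\,e^-=\sigma}p_e\,V(e^+,xM_e).
\]

\begin{lemma}\label{lem:basic}
The following hold for an $R$-bounded system.
\begin{enumerate}[label=(\alph*)]
\item For nonzero nonnegative vectors $x$ and $v$, the vectors $xM_e/\|xM_e\|$ and $M_ev/\|M_ev\|$ lie in $\calB$.
\item If $V$ is admissible, $\beta\in\mathbb R$, and $|\calT V-V-\beta|\le\xi$ on $\Sigma\times\calB$, then $|\lambda-\beta|\le\xi$.
\item There are probability measures $\mu_\sigma$ on $\calB$ and numbers $b^*_\sigma$ such that
\[
V^*(\sigma,x)=b^*_\sigma+\int\log\ip{x}{v}\,\mu_\sigma(dv)
\]
satisfies $\calT V^*=V^*+\lambda$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:tilt}. For a single matrix, $\lambda$ is the log-Perron-Frobenius eigenvalue and $V^*(x)=\log\ip{x}{v}$, with $v$ the right eigenvector. The lemma then reduces to the argument of~\citet{Mou19}.

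\subsection{Interpolation for Log-Partition Functions}

The measures $\mu_\sigma$ can be very irregular. However, they enter $V^*$ only through the kernel $\log\ip{x}{v}$. As a function of $(\log x_i)_{i\in[k]}$, this is the log-partition function of an exponential family on $k$ points, and its regularity does not depend on $v$. The next theorem, proved in Appendix~\ref{app:tilt}, quantifies this.

\begin{theorem}\label{thm:interp}
Let $R\ge1$ and $m\ge k$ be integers, and put $\Lambda=2^{3m}$ and $\eta=2^{-9m}$. There is an explicit set $G\subset[2^{-3R},4]^k$ of at most $(2^{14}kR)^k\binom{m+k}{k}$ rational points, and there are Borel functions $\ell_g:\calB\to\mathbb R$, $g\in G$, with the following properties. For all $x\in\calB$ and all nonzero nonnegative vectors $v$,
\[
\sum_g\ell_g(x)=1,\qquad\sum_g|\ell_g(x)|\le\Lambda,\qquad
\Big|\log\ip{x}{v}-\sum_g\ell_g(x)\log\ip{g}{v}\Big|\le\eta .
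\]
\end{theorem}

The kernel is symmetric, and we use the theorem once in each variable. In the variable $v$, it lets us replace $\mu_\sigma$ by a signed measure on $G$. In the variable $x$, it lets us verify the hypothesis of Lemma~\ref{lem:basic}(b) by looking only at $G$. We never iterate a discretized operator, so we need no stability estimate for one.

\section{Upper Bound on the Running Time: the Smooth-and-Fit Algorithm}

The algorithm has two components. The first turns the chain into an $R$-bounded system, and the second computes the exponent of any such system. The proofs for Sections~\ref{sec:smooth}--\ref{sec:analysis} are in Appendix~\ref{app:upper}.

\subsection{Smoothing Rule: Rare Restarts}\label{sec:smooth}

The entropy rate is not continuous in the matrices $M_y$, because a small perturbation can change the stationary law. We therefore perturb the chain by restarting it from a law close to $\pi$. For an integer $n\ge2$ let $\epsilon=n^{-2}$, and define
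\[
\pi'=(1-\epsilon)\pi+\frac{\epsilon}{k}\one^\top,\qquad
M'_y=(1-\epsilon)M_y+\frac{\epsilon}{r}\one\pi' .
\]
The \emph{smoothed system} has $\Sigma=[k]$. For each triple $(i,y,j)$ it has an edge from $i$ to $j$ with probability $M'_y(i,j)$ and matrix $M'_y$. It is $R$-bounded with $R=\lceil\log_2(krn^4)\rceil$.

\begin{lemma}\label{lem:smooth}
The Lyapunov exponent $\lambda$ of the smoothed system satisfies
\[
|h+\lambda|\le\frac{2\log(2kr)}{n}.
\]
\end{lemma}

\subsection{Fitting Rule: Regularized Least Squares}

Given an $R$-bounded system and a precision $N$, let
\begin{equation}\label{eqn:m}
m=N+6+\left\lceil\log_2\left(|\Sigma|(2^{15}kR)^k\right)\right\rceil,
\end{equation}
and take $G$, $\Lambda$ and $\eta$ from Theorem~\ref{thm:interp}. Our unknowns are the real numbers $\beta$, $b_\sigma$ and $c_{\sigma,g}$, for $\sigma\in\Sigma$ and $g\in G$. They define an admissible function and its residual,
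\begin{align*}
V(\sigma,x)&=b_\sigma+\log\ip{x}{\one}+\sum_{g\in G}c_{\sigma,g}\big(\log\ip{x}{g}-\log\ip{x}{\one}\big),\\
\Res&=\calT V-V-\beta .
\end{align*}
For $x\in G$, each logarithm that appears in $\Res(\sigma,x)$ has its argument in $[2^{-7R},2^{7R}]$. On this interval we use a rational substitute.

\begin{lemma}\label{lem:log}
In time polynomial in $R+m$ one can construct a rational function $\Lg$, with rational coefficients, degree $O((R+m)^2)$, and a denominator which is positive on $(0,\infty)$, such that $|\Lg t-\log t|\le\eta$ for all $t\in[2^{-7R},2^{7R}]$.
\end{lemma}

Let $\widetilde{\Res}$ be the residual with each logarithm replaced by $\Lg$, and fix a vertex $\sigma_0$. The fitting rule minimizes the quadratic function
\begin{equation}\label{eqn:J}
J(\beta,b,c)=\sum_{\sigma\in\Sigma}\sum_{x\in G}\widetilde{\Res}(\sigma,x)^2+\eta^2\sum_{\sigma\in\Sigma}\sum_{g\in G}c_{\sigma,g}^2+b_{\sigma_0}^2
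\end{equation}
by solving its normal equations, and returns the optimal value $\hat\beta$ of $\beta$.

\subsection{Running Time Analysis}\label{sec:analysis}

We begin with the guarantee for the fitting rule. It involves neither a contraction rate of the matrices nor the mixing time of $\Pi$.

\begin{proposition}\label{prop:fit}
For an $R$-bounded system with rational data of length $L$, the function $J$ has a positive definite Hessian, and $|\hat\beta-\lambda|\le2^{-N}$. The number $\hat\beta$ is computed in time $L^{O(1)}(k+R+N)^{O(k)}$.
\end{proposition}

Every system of positive rational matrices is $O(L)$-bounded, so its Lyapunov exponent can be computed in time $(L+N)^{O(k)}$. Combining the two rules gives our main result.

\begin{theorem}\label{thm:upper}\hfill
\begin{enumerate}[label=(\alph*)]
\item A deterministic algorithm computes the entropy rate of every hidden Markov chain in time $L^{O(1)}(k+N)^{O(k)}$. Thus $d(k)=O(k)$, and under ETH $d(k)=\Theta(k)$.
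\item For all $k,r,N$ there is a rational function $\Phi$ of the entries of $\pi$ and $(M_y)_{y\in\calY}$, of degree at most $r^{O(1)}(k+N)^{O(k)}$, with the following property. For every chain with $k$ states, $r$ symbols and real parameters, the denominator of $\Phi$ is positive and $|h-\Phi(\pi,M)|\le2^{-N}$. For fixed $k$ and $r$, the coefficients of $\Phi$ are rational numbers which can be computed in time polynomial in $N$.
\end{enumerate}
\end{theorem}

For example, the capacity of the Gilbert-Elliott channel is $\log2$ minus the entropy rate of its two-state noise, see~\citet{MB89}. It can therefore be computed in time polynomial in $L$ and $N$.

\subsection{Consequences: Markov Capacity and Lyapunov Exponents}

A finite-state channel is given by an initial state and by the probabilities $W(y,s'\mid z,s)$ of producing output $y$ and moving to state $s'$, on input $z$ in state $s$. Its \emph{Markov capacity of order $\nu$} is
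\[
C_\nu=\sup\ \lim_{n\to\infty}\frac1n I(Z_1,\ldots,Z_n;Y_1,\ldots,Y_n),
\]
where the supremum is over the stationary Markov inputs $Z$ of order $\nu$. Since the approximation in Theorem~\ref{thm:upper}(b) is uniform, it can be optimized globally.

\begin{theorem}\label{thm:capacity}
Fix the order $\nu$, the number of channel states, and the sizes of the two alphabets. For every channel with rational data of length $L$, the Markov capacity $C_\nu$ can be computed within $2^{-N}$ in time polynomial in $L+N$.
\end{theorem}

For a general matrix system, replacing the zeros by small numbers can move the exponent by too much. We get around this by first passing to a suitable family of supports.

\begin{theorem}\label{thm:nonneg}
Fix a matrix system with rational probabilities and nonnegative rational $k\times k$ matrices. Either $\lambda=-\infty$, or $\lambda$ can be computed within $2^{-N}$ in time $c\,(N+1)^{O(k)}$, where $c$ depends on the system.
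\end{theorem}

Here we do not claim that $c$ is polynomial in the length of the data. The theorem also applies to the relative entropy rate of one fixed hidden Markov chain with respect to another, when the first is irreducible and the second has a positive initial law. This rate equals $-h-\lambda$, where $h$ is the entropy rate of the first chain, and $\lambda$ is the exponent of the matrices of the second chain driven by the first. Both theorems are proved in Appendix~\ref{app:conseq}.

\begin{appendices}

\section{Lower Bound on the Running Time}\label{app:lower}

Both parts of Theorem~\ref{thm:lower} follow from one reduction.

\begin{lemma}\label{lem:reduction}
Let a 3-CNF formula have $n$ clauses, and let $2\le\kappa\le n$. Its satisfying assignments can be counted in time $n^{O(1)}2^{O(n/\kappa)}$, with at most three calls to an algorithm that computes the entropy rate. Each call is to an irreducible state-emitting chain with $3\kappa+2$ states, and has $L+N\le n^{O(1)}2^{O(n/\kappa)}$.
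\end{lemma}

\begin{proof}
We may assume that every variable occurs in some clause. Let $\mathcal N$ be the number of satisfying assignments.

\emph{Letters.} Split the clauses into $\kappa$ nonempty groups of at most $\lceil n/\kappa\rceil$ clauses. A \emph{letter of color $c$} is an assignment to the variables of group $c$ that satisfies all its clauses. Letters of different colors are regarded as distinct. If some color has no letter then $\mathcal N=0$. Otherwise the number $A$ of letters satisfies $\kappa\le A\le\kappa8^{\lceil n/\kappa\rceil}$.

For each variable, list the groups in which it occurs. For each two consecutive groups in the list, form the difference between the values that they give to the variable. There are at most $3n$ such differences, each with values in $\{-1,0,1\}$. Distribute them among $\kappa$ bundles of size at most $\lceil3n/\kappa\rceil$, and add the differences in each bundle with weights $1,2,4,\ldots$. Such a sum vanishes only if all its terms do, as one sees by looking at the first nonzero term.

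Let $b_i(y)$ be the contribution of the letter $y$ to the sum of bundle $i$. It is an integer with $|b_i(y)|\le B:=2^{\lceil3n/\kappa\rceil}$. For a word $w$ put $S_i(w)=\sum_tb_i(w_t)$. Call $w$ \emph{good} if it has exactly one letter of each color and $S_i(w)=0$ for all $i$. There are exactly $\kappa!\,\mathcal N$ good words.

\emph{The chains.} Put
\[
T=\left\lceil\log_2\left(20(2\kappa+3)A^{\kappa+1}\right)\right\rceil,\qquad\delta=2^{-T(B+1)},
\]
and let $u\in\{1,2,3\}$. We define $3\kappa+1$ components $j$, each with letter weights $a_j(y)$ and a prior weight $g_j$:
\[
\begin{array}{lll}
\text{one base component:}&a_j(y)=\delta,&g_j=u;\\[2pt]
\text{two for each bundle}~i:&a_j(y)=\delta\,2^{\pm Tb_i(y)},&g_j=1;\\[2pt]
\text{one for each color}~c:&a_j(y)=\delta\,1\{y~\text{is not of color}~c\},&g_j=\delta^{-\kappa-1}.
\end{array}
\]
The sums $s_j=\sum_ya_j(y)$ satisfy $0<s_j\le A2^{-T}\le1/2$. Let
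\[
\Gamma_u=\sum_j\frac{g_j}{1-s_j},\qquad\rho_j=\frac{g_j}{(1-s_j)\Gamma_u}.
\]
The hidden states are the components and one more state $*$, in which the chain starts. State $*$ emits a separator $\#$, and state $j$ emits the letter $y$ with probability $a_j(y)/s_j$. From $*$ the chain moves to $j$ with probability $\rho_js_j$, and otherwise stays at $*$. From $j$ it stays with probability $s_j$, and otherwise moves to $*$.

The output consists of IID, possibly empty, words, each followed by $\#$. Such a word $W$ has law
\[
\Pr(W=w)=\sum_j\rho_j(1-s_j)\prod_ta_j(w_t)=\frac{\delta^{|w|}(u+Z(w))}{\Gamma_u},
\]
where
\[
Z(w)=\sum_{i=1}^\kappa\left(2^{TS_i(w)}+2^{-TS_i(w)}\right)+\delta^{-\kappa-1}\,\big|\{\text{colors missing from}~w\}\big|.
\]
The mean length of a word with its separator is $\tau_u=\sum_j\rho_j/(1-s_j)\le2$. Applying the Shannon-McMillan-Breiman theorem and the law of large numbers at the times of the separators, the entropy rate is $h_u=H(W)/\tau_u$.

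\emph{Recovering the count.} With $\varphi(t)=t\log t$, define
\[
F(u)=\sum_w\varphi\left(\delta^{|w|}(u+Z(w))\right)=\Gamma_u\left(\log\Gamma_u-\tau_uh_u\right).
\]
Each summand is $\delta^{|w|}\varphi(u+Z(w))$ plus an affine function of $u$. Therefore
\begin{equation}\label{eqn:second}
\delta^{-\kappa}\big(F(1)-2F(2)+F(3)\big)=\sum_w\delta^{|w|-\kappa}\,\psi(Z(w)),
\end{equation}
where $\psi(z)=\varphi(z+1)-2\varphi(z+2)+\varphi(z+3)$. Since $\varphi''(t)=1/t$, we have $1/(z+3)\le\psi(z)\le1/(z+1)$.

Each good word contributes exactly $\psi(2\kappa)$ to~\eqref{eqn:second}. Every other word belongs to one of three classes, which we bound using $A\delta\le1/2$.
\begin{itemize}
\item Words that miss a color have $\psi(Z(w))\le\delta^{\kappa+1}$, and contribute at most $\delta\sum_{l\ge0}(A\delta)^l\le2\delta$.
\item Words of length $\kappa$ with some $S_i(w)\ne0$ have $Z(w)\ge2^T$, and contribute at most $A^\kappa2^{-T}$.
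\item Words longer than $\kappa$ contribute at most $\delta^{-\kappa}\sum_{l>\kappa}(A\delta)^l\le2A^{\kappa+1}\delta$.
\end{itemize}
The total is at most $5A^{\kappa+1}2^{-T}\le\psi(2\kappa)/4$. Hence~\eqref{eqn:second}, divided by $\psi(2\kappa)$, is within $1/4$ of the integer $\kappa!\,\mathcal N$.

The numbers $\Gamma_u$ and $\tau_u$ are explicit rationals, and $\log\Gamma_u=O(\kappa TB)$. So $N=O(\kappa TB)$ bits of $h_1,h_2,h_3$ determine this quotient within $1/8$, and rounding gives $\mathcal N$. The lengths of the three inputs and the remaining work are polynomial in $n,A,T,B$, and thus at most $n^{O(1)}2^{O(n/\kappa)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For part (a) take $\kappa=n$. Then Lemma~\ref{lem:reduction} is a polynomial-time reduction from the \#P-complete problem of counting the satisfying assignments of a 3-CNF formula. To obtain a binary alphabet, encode the symbols by binary strings of a common length $l=O(\log n)$. Let the new chain choose a transition of the old one, remember it in its state, and emit the code of its symbol one bit at a time. It has polynomially many states, and its entropy rate is the old one divided by $l$.

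For part (b) fix $k\ge8$ and take $\kappa=\lfloor(k-2)/3\rfloor$. An algorithm with running time $O((L+N)^d)$, where $d\ge1$, then decides satisfiability in time $O(n^{Cd}2^{Cdn/k})$, for an absolute constant $C$. Under ETH this forces $d\ge\gamma_0k/C$. Hence $d(k)\ge\gamma_0k/C$ as soon as this number exceeds one.
\end{proof}

\section{Random Products of Tilted Matrices}\label{app:tilt}

\begin{proof}[Proof of Lemma~\ref{lem:basic}]\hfill
\begin{enumerate}[label=(\alph*)]
\item Comparing the two sums term by term,
\[
\frac{(M_ev)(i)}{(M_ev)(i')}\le\max_j\frac{M_e(i,j)}{M_e(i',j)}\le2^{2R}.
\]
So each entry of $M_ev/\|M_ev\|$ is at least $2^{-2R}/k\ge2^{-3R}$. The argument for $xM_e$ is the same.

\item Let $x_0=\one^\top/k$ and $x_t=x_0M_{e_1}\cdots M_{e_t}$, and let $\sigma_t$ be the vertex at time $t$. By part (a), $x_t/\|x_t\|\in\calB$ for all $t$. The function $\calT V-V$ does not change when $x$ is rescaled. Summing conditional expectations gives
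\[
\left|\E V(\sigma_n,x_n)-V(\sigma_0,x_0)-n\beta\right|\le n\xi .
\]
Now $V(\sigma_n,x_n)$ differs from $\log\|M_{e_1}\cdots M_{e_n}\|$ by a bounded amount. Divide by $n$ and let $n\to\infty$.

\item Consider the families $(\mu_\sigma)_{\sigma\in\Sigma}$ of probability measures on $\calB$. They form a convex set which is compact in the weak topology. Map such a family to the family whose $\sigma$-th member is the law of $M_ev/\|M_ev\|$, where $e$ is a random edge leaving $\sigma$ and $v$ is drawn from $\mu_{e^+}$. By part (a) this map is well defined, and it is affine and continuous. Any limit point of the Ces\`aro averages of an orbit is therefore a fixed point.

Take a fixed point, and let $U(\sigma,x)=\int\log\ip{x}{v}\,\mu_\sigma(dv)$. Since
\[
\log\ip{xM_e}{v}=\log\Big\langle x,\frac{M_ev}{\|M_ev\|}\Big\rangle+\log\|M_ev\|,
\]
we have $(\calT U)(\sigma,x)=U(\sigma,x)+a_\sigma$, where $a_\sigma$ does not depend on $x$. As $\Pi$ is irreducible, there are a vector $b^*$ and a number $\beta$ with $a+\Pi b^*-b^*=\beta\one$. Then $V^*=U+b^*$ is admissible and $\calT V^*=V^*+\beta$. Part (b) shows that $\beta=\lambda$.\qedhere
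\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:interp}]
Let $\omega=2^{-12}$. An \emph{anchor} is a number $2^{-j}(1+l\omega/k)$, with integers $0\le j\le3R$ and $0\le l<k/\omega$. There are at most $2^{14}kR$ anchors. Let $G$ consist of the points
\[
g(a,\alpha)=\big(a_i(1+\omega\alpha_i/m)\big)_{i\in[k]},
\]
where $a_1,\ldots,a_k$ are anchors and $\alpha_1,\ldots,\alpha_k$ are nonnegative integers with sum at most $m$. This set has the stated size and range.

Given $x\in\calB$, let $a_i$ be the largest anchor not exceeding $x_i$. Then $x_i=a_i(1+z_i)$ with $0\le z_i\le\omega/k$, so $z$ lies in the simplex $S=\{z\ge0:\sum_iz_i\le\omega\}$. Put $t_i=mz_i/\omega$ for $i\in[k]$, and define $t_0$ and $\alpha_0$ by $\sum_{i=0}^kt_i=\sum_{i=0}^k\alpha_i=m$. Set
\[
\ell_{g(a,\alpha)}(x)=\prod_{i=0}^k\binom{t_i}{\alpha_i},
\]
and set $\ell_g(x)=0$ at the remaining points of $G$.

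As a function of $z$, this product is a polynomial of degree at most $m$. It equals one at the node $z=\omega\alpha/m$. It vanishes at any other node $\omega\alpha'/m$, because $\alpha'_i<\alpha_i$ for some $i\in\{0,\ldots,k\}$. The number of nodes is $\binom{m+k}{k}$, which is the dimension of the space of polynomials of degree at most $m$. So these products form a Lagrange basis, and reproduce every such polynomial. In particular they sum to one.

For real $t\ge0$ the function $(1+\zeta)^t$ is holomorphic and bounded by $2^t$ on the unit disc. By Cauchy's estimate, $|\binom tl|\le2^t$ for all $l\ge0$. Hence
\[
\sum_g|\ell_g(x)|\le2^m\binom{m+k}{k}\le2^{2m+k}\le\Lambda .
\]

Finally, let $v$ be nonzero and nonnegative, and define the probability vector $u_i=a_iv_i/\ip{a}{v}$. For all $z\in S$,
\[
\log\sum_ia_i(1+z_i)v_i=\log\ip{a}{v}+\log(1+\ip{u}{z}),\qquad0\le\ip{u}{z}\le\omega .
\]
Truncating the logarithmic series gives a polynomial in $z$ of degree at most $m$, with error at most $\omega^{m+1}$ on $S$. The interpolation error is therefore at most $(1+\Lambda)\omega^{m+1}\le\Lambda\omega^m=\eta$.
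\end{proof}

\section{Upper Bound on the Running Time: the Smooth-and-Fit Algorithm}\label{app:upper}

\begin{proof}[Proof of Lemma~\ref{lem:blocks}]
Let $\bar H_n(x)=H(Y_1,\ldots,Y_n\mid X_0)$ when $X_0$ has law $x$. This is linear in $x$, and $\bar H_n(x)\le H_n(x)\le\bar H_n(x)+\log k$. The difference $H_{t+n}(q)-H_t(q)$ is the entropy of $Y_{t+1},\ldots,Y_{t+n}$ given the earlier symbols. Adding $X_t$ to the conditioning, or dropping the conditioning, we get
\[
\bar H_n(qP^t)\le H_{t+n}(q)-H_t(q)\le\bar H_n(qP^t)+\log k .
\]
Average over $0\le t<T$. As $T\to\infty$ with $n$ fixed, the middle term averages to $nH_T(q)/T+o(1)$. So all the limit points of $H_T(q)/T$ lie in the interval from $\bar H_n(\pi)/n$ to $(\bar H_n(\pi)+\log k)/n$. This interval also contains $H_n(\pi)/n$, and its length tends to zero as $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
The matrices $M'_y$ define a hidden Markov chain, with some entropy rate $h'$. They are positive, so the probability of a word is within a constant factor of the norm of the corresponding product. Hence $\lambda=-h'$.

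The new transition matrix is $(1-\epsilon)P+\epsilon\one\pi'$. Its stationary law is
\[
\epsilon\sum_{t\ge0}(1-\epsilon)^t\pi'P^t\ge(1-\epsilon)\pi .
\]
Also $M'_y\ge(1-\epsilon)M_y$. The two stationary chains can thus be coupled so that their first $n$ symbols differ with probability at most $(n+1)\epsilon\le2/n$. By Fano's inequality, the entropies of these two blocks differ by at most $\log2+2\log r$. Applying Lemma~\ref{lem:blocks} to both chains gives $n|h-h'|\le2\log k+\log2+2\log r$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:log}]
Let $K=7R+9m+2$, and for $t>0$ let $z_j(t)=2^j/(2t+3\cdot2^j)\in(0,1/3)$. Then
\[
\log\frac{t+2^K}{t+2^{-K}}=\sum_{j=-K}^{K-1}\log\frac{1+z_j(t)}{1-z_j(t)}=\sum_{j=-K}^{K-1}\sum_{i\ge0}\frac{2z_j(t)^{2i+1}}{2i+1}.
\]
On $[2^{-7R},2^{7R}]$ the left side is within $2^{7R-K}$ of $K\log2-\log t$. Let $S(t)$ be the right side restricted to $i<K$. The omitted terms sum to at most $2K9^{-K}\le2^{-K}$. So $\Lg t=S(1)-S(t)$ has error at most $2^{7R+2-K}=\eta$. The other properties are clear from the formula.
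\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fit}]
Let $D=|\Sigma||G|$. By~\eqref{eqn:m} we have $m\ge k$, and
\[
D\le|\Sigma|(2^{14}kR)^k2^{m+k}\le2^{2m}.
\]

\emph{Uniqueness.} The quadratic part of $J$ vanishes only if $c=0$, $b_{\sigma_0}=0$ and $\Pi b-b=\beta\one$. Since $\Pi$ is irreducible, this forces $\beta=0$ and $b=0$. So the Hessian is positive definite.

\emph{The form of the residual.} Write $\gamma(c)=\max_\sigma\sum_g|c_{\sigma,g}|$. As a function of $x$, the residual $\Res(\sigma,x)$ is a constant plus a linear combination of functions $\log\ip{x}{v}$, where $v$ is one of $\one$, $g$, $M_e\one$, $M_eg$. The absolute values of the coefficients sum to at most $2+4\gamma(c)$. Lemma~\ref{lem:log} and Theorem~\ref{thm:interp} therefore give, respectively,
\begin{align}
\max_{\Sigma\times G}|\Res-\widetilde{\Res}|&\le(2+4\gamma(c))\,\eta,\label{eqn:round}\\
\sup_{\Sigma\times\calB}|\Res|&\le\Lambda\max_{\Sigma\times G}|\Res|+(2+4\gamma(c))\,\eta.\label{eqn:extend}
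\end{align}

\emph{The minimum is small.} Take $V^*$ from Lemma~\ref{lem:basic}(c), and subtract a constant so that $b^*_{\sigma_0}=0$. Choose
\[
\beta=\lambda,\qquad b=b^*,\qquad c_{\sigma,g}=\int\ell_g(v)\,\mu_\sigma(dv).
\]
Then $\sum_gc_{\sigma,g}=1$ and $\gamma(c)\le\Lambda$, so $V(\sigma,x)=b^*_\sigma+\sum_gc_{\sigma,g}\log\ip{x}{g}$. Theorem~\ref{thm:interp}, with the roles of $x$ and $v$ exchanged, shows that $|V-V^*|\le\eta$ at every positive vector. Hence $|\Res|\le2\eta$. By~\eqref{eqn:round}, $|\widetilde{\Res}|\le(4+4\Lambda)\eta\le5\Lambda\eta$ on $\Sigma\times G$. It follows that
\[
\min J\le25D\Lambda^2\eta^2+|\Sigma|\Lambda^2\eta^2\le\big(6\sqrt D\Lambda\eta\big)^2 .
\]

\emph{The minimizer is accurate.} At the minimizer, the first two terms of~\eqref{eqn:J} give
\[
\max_{\Sigma\times G}|\widetilde{\Res}|\le6\sqrt D\Lambda\eta,\qquad
\gamma(c)\le\sqrt D\,\Big(\sum_{\sigma,g}c_{\sigma,g}^2\Big)^{1/2}\le6D\Lambda .
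\]
So $2+4\gamma(c)\le25D\Lambda$, and by~\eqref{eqn:round} we have $|\Res|\le31D\Lambda\eta$ on $\Sigma\times G$. Now~\eqref{eqn:extend} yields
\[
\sup_{\Sigma\times\calB}|\Res|\le56D\Lambda^2\eta\le2^{6+2m+6m-9m}\le2^{-N}.
\]
By Lemma~\ref{lem:basic}(b), $|\hat\beta-\lambda|\le2^{-N}$.

\emph{Running time.} The normal equations have $D+|\Sigma|+1$ unknowns. Their coefficients are rational numbers which can be formed exactly in time polynomial in $L,D,R,m$. A rational linear system can be solved exactly in time polynomial in its length. Finally, $|G|\le(2^{14}kR(m+1))^k$ and $m=O(N+\log|\Sigma|+k\log(2kR))$. The inequality
\begin{equation}\label{eqn:absorb}
(\log t)^k\le k^kt,\quad\text{for}~t\ge1,
\end{equation}
applied to $t=|\Sigma|\le L$, shows that $D\le L^2(k+R+N)^{O(k)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
For part (a), compute $\pi$ from the linear system~\eqref{eqn:pi}, in time polynomial in $L$. Apply the smoothing rule with $n=2^{N+2}\lceil\log_2(2kr)\rceil$, so that $R=O(N+\log(kr))$. Apply the fitting rule with precision $N+1$, and return $-\hat\beta$. By Lemma~\ref{lem:smooth} and Proposition~\ref{prop:fit} the error is at most $2^{-N}$. The time is $L^{O(1)}(k+N+\log r)^{O(k)}$, and~\eqref{eqn:absorb} with $t=r\le L$ removes the term $\log r$.

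For part (b), note that the error bounds did not use the rationality of the parameters, and that $n$, $R$, $m$, $G$ and $\Lg$ depend only on $k,r,N$. Regard the entries of $\pi$ and $M$ as variables. The edge probabilities and the arguments of $\Lg$ are polynomials of degree at most one in these variables, and they are positive at every chain. There are $O(r|G|^2)$ such arguments. Let $\Omega$ be the product of the denominators of $\Lg$ evaluated at all of them. It is a polynomial which is positive at every chain.

The coefficients of the quadratic function $\Omega^2J$ are polynomials in $(\pi,M)$, of degree polynomial in $r,D,R,m$. By Cramer's rule, $\Phi=-\hat\beta$ is a ratio of two determinants of order $D+k+1$ with such entries. This gives the bound on the degree. The denominator is the determinant of the Hessian of $\Omega^2J$, so it is positive at every chain. When $k$ and $r$ are fixed, so is the number of variables. The two determinants can then be expanded in time polynomial in $N$, by evaluating them on an integer grid and interpolating.
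\end{proof}

\section{Markov Capacity and Lyapunov Exponents}\label{app:conseq}

\begin{proof}[Proof of Theorem~\ref{thm:capacity}]
We use the following result of~\citet{Ren92}. For a fixed number of variables, one can decide whether a system of polynomial equalities and inequalities with rational coefficients has a real solution, in time polynomial in the number of polynomials, their degrees, and the lengths of their coefficients.

A stationary Markov input is specified by its transition probabilities and by a stationary law on blocks of $\nu$ symbols. Take the last $\nu$ inputs, together with the channel state, as the hidden state. Then $Z$, $Y$ and $(Z,Y)$ are hidden Markov chains with a common $P$ and $q$. Their parameters are polynomials of bounded degree in the parameters of the input, and the information rate is $h_Z+h_Y-h_{(Z,Y)}$.

Adjoin the vectors $\pi$ and $a$ of~\eqref{eqn:pi} as variables. The feasible values of all the variables are then described by a fixed number of polynomial constraints of bounded degree, in a fixed number of variables. Applying Theorem~\ref{thm:upper}(b) three times with precision $N+3$, we obtain in polynomial time a rational function $\Psi$ which is within $2^{-N-1}$ of the information rate on the feasible set. Its denominator is positive there. For a rational $t$, we can therefore decide in polynomial time whether $\Psi>t$ at some feasible point. After $O(N)$ steps of bisection we know $\sup\Psi$ within $2^{-N-1}$, and hence $C_\nu$ within $2^{-N}$.
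\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonneg}]
In this proof constants may depend on the system.

\emph{Step 1: components.} Form the directed graph on $\Sigma\times[k]$ which has an arc from $(e^-,i)$ to $(e^+,j)$ whenever $M_e(i,j)>0$. For a strongly connected component $K$, let $M^K_e$ retain only the entries whose arcs have both ends in $K$, and let $\lambda_K$ be the exponent of these matrices. We check the standard fact that $\lambda=\max_K\lambda_K$.

Clearly $\lambda\ge\lambda_K$. Fix a real $a>\max_K\lambda_K$. By bounded convergence there is an $l$ such that, for each $K$ and from each starting vertex,
\[
\E\max\left\{\log\|M^K_{e_1}\cdots M^K_{e_l}\|,\ (a-1)l\right\}\le al .
\]
Cut time into blocks of length $l$, and use submultiplicativity and the strong law for bounded martingale differences. Almost surely,
\[
\log\|M^K_{e_{s+1}}\cdots M^K_{e_t}\|\le a(t-s)+o(n),\quad\text{uniformly in}~0\le s\le t\le n .
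\]
A path changes component fewer than $k|\Sigma|$ times. Summing over the components visited and the times of the changes gives $\|M_{e_1}\cdots M_{e_n}\|\le e^{an+o(n)}$. So $\lambda\le a$. From now on we fix $K$ and write $M_e$ for $M_e^K$.

\emph{Step 2: a minimal support.} A \emph{face} is a pair $(\sigma,S)$ with $\{\sigma\}\times S\subseteq K$, where $S$ may be empty. An edge $e$ leaving $\sigma$ moves this face to $(e^+,Se)$, where
\[
Se=\{j:M_e(i,j)>0~\text{for some}~i\in S\}.
\]
The faces thus form a finite Markov chain. If all its recurrent faces are empty, then the product is eventually zero and $\lambda_K=-\infty$. Otherwise choose a nonempty recurrent face $(\sigma_*,S_*)$ with $|S_*|$ as small as possible, and let $\calC$ be its recurrent class. All the faces in $\calC$ are nonempty. A \emph{loop} is a nonempty path that moves $(\sigma_*,S_*)$ to itself.

We claim that each $S\subseteq S_*$ is moved to $\emptyset$ or to $S_*$ by some loop. Follow a path along which $(\sigma_*,S)$ reaches a recurrent face. Since $(\sigma_*,S_*)$ is recurrent, we can extend this path to a loop. The image of $(\sigma_*,S)$ is then a recurrent face whose set is contained in $S_*$, and minimality proves the claim.

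Every loop fixes both $\emptyset$ and $S_*$. Applying the claim in turn to the current image of each singleton of $S_*$, and concatenating, we obtain one loop $w_*$ that moves every singleton to $\emptyset$ or to $S_*$. In the matrix product along $w_*$, restricted to $S_*\times S_*$, every row is either zero or positive.

\emph{Step 3: restriction to $\calC$.} Consider the random walk on $\calC$ in which the move from $(\sigma,S)$ along $e$ carries the submatrix of $M_e$ with rows $S$ and columns $Se$. These rectangular matrices have no zero column. Let $A_1,A_2,\ldots$ be the matrices met by the walk.

We can regard such a walk as a matrix system. For each face fix a surjection from $[k]$ onto its set. If a matrix $A$ leads from a face with surjection $f$ to a face with surjection $f'$, replace it by the $k\times k$ matrix
\begin{equation}\label{eqn:square}
(i,j)\mapsto\frac{A(f(i),f'(j))}{|\{j':f'(j')=f'(j)\}|}.
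\end{equation}
This operation respects products and positivity, and changes norms by a factor of at most $k$.

The exponent of this system is $\lambda_K$. It is at most $\lambda_K$, because $\|A_1\cdots A_n\|$ is the sum of those rows of $M_{e_1}\cdots M_{e_n}$ which belong to the starting face. Conversely, since $K$ is strongly connected, every vertex of $K$ belongs to some face of $\calC$. So no row of the product grows at a larger rate.

\emph{Step 4: smoothing.} Let $A_t^\epsilon$ be obtained by adding $\epsilon\in(0,1)$ to each entry of $A_t$, and let $\lambda^\epsilon\ge\lambda_K$ be the resulting exponent. Put $x_t=\one^\top A_1\cdots A_t$, which is a positive vector, and let $\chi_t=\|x_t\|/\min_ix_t(i)$. Since no column is zero, there is a constant $C>1$ such that
\[
\chi_{t+1}\le C\chi_t,\qquad x_tA^\epsilon_{t+1}\le(1+C\epsilon\chi_t)\,x_{t+1}\quad\text{entrywise}.
\]
Iterating the second inequality gives
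\[
\lambda^\epsilon-\lambda_K\le\sup_t\E\log(1+C\epsilon\chi_t).
\]

Suppose that at time $t$ the walk has just traversed $w_*$, starting from $(\sigma_*,S_*)$. Then $x_t$ is a nonnegative combination of finitely many fixed positive rows. The ratio bound of Lemma~\ref{lem:basic}(a) applies to these rows, so $\chi_t\le C$ after enlarging $C$. We may also assume that $\chi_0\le C$.

Since $\calC$ is a finite recurrent class, there are $l\ge1$ and $p\in(0,1)$ such that from any face, the next $l$ steps contain such a traversal with probability at least $p$. Hence
\[
\Pr\left(\chi_t>C^{jl+1}\right)\le(1-p)^j,\quad\text{for all}~t,j\ge0 .
\]
So $\sup_t\E\chi_t^\theta<\infty$ for some $\theta\in(0,1]$. The inequality $\log(1+z)\le z^\theta/\theta$ now gives
\[
0\le\lambda^\epsilon-\lambda_K\le C'\epsilon^\theta .
\]

Choose $\epsilon$ to be a power of two with $C'\epsilon^\theta\le2^{-N-1}$ and $\log(1/\epsilon)=O(N)$. After the replacement~\eqref{eqn:square}, the smoothed system is $O(N)$-bounded and has data of length $O(N)$. Proposition~\ref{prop:fit} computes $\lambda^\epsilon$ within $2^{-N-1}$ in the stated time. Taking the maximum over the components with $\lambda_K>-\infty$ completes the proof.
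\end{proof}

\end{appendices}

\end{document}
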